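\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand\Id{\mathrm{Id}}
\newcommand\Crit{\mathrm{Crit}}
\newcommand\wt{\widetilde}
\newcommand\di{\partial}

\begin{document}
\title{\'Etale maps of affine algebraic manifolds}
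\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 14R10, 14R15, 32E30. Secondary 14R20, 32Q56, 58K05.}
\keywords{\'Etale morphisms, homotopy principle, Runge approximation, Keller maps, critical points, flexible manifolds.}

\begin{abstract}
We prove a homotopy principle for \'etale morphisms of complex algebraic manifolds. If $X$ is an affine algebraic manifold, then some cylinder $X\times\C^k$ admits an \'etale morphism to an affine space if and only if the tangent bundle of $X$ is algebraically stably trivial. The analogous result holds for morphisms to any flexible manifold. It follows that a closed algebraic submanifold of large codimension in $\C^M$ has an \'etale algebraic tubular neighborhood defined on its entire normal bundle. We also prove a Runge theorem: after adding a fixed number of variables, every holomorphic map with Jacobian one on a convex domain is a limit of polynomial maps with Jacobian one. Finally, on $\C^n$ with $n\ge 3$, holomorphic functions with a finite critical locus can be approximated by polynomials with the same critical locus.
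\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Stein manifolds carry many holomorphic maps of maximal rank. A function without critical points always exists, by Gunning and Narasimhan \cite{GN} in dimension one and by Forstneri\v c \cite{F:Acta} in all dimensions, and this remains true in the presence of singularities \cite{F:spaces}. Immersions into Euclidean spaces of higher dimension, and submersions to those of lower dimension, obey the homotopy principle \cite{GE,Gromov,F:Acta}. Regular maps of affine algebraic manifolds are far more rigid. It is pointed out at the beginning of \cite{F:spaces} that a once punctured compact curve of positive genus has no noncritical regular function. In genus one this happens although the tangent bundle is algebraically trivial. One remedy is to admit transcendental functions of finite order \cite{FO}.

Here we stay in the algebraic category and show that the rigidity disappears on cylinders over the manifold. The simplest case of our main result, Theorem \ref{th:mainbis}, reads as follows.

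\begin{theorem}
\label{th:main}
Let $X$ be an affine algebraic manifold of dimension $n$. There is an \'etale morphism $X\times\C^k\to\C^{n+k}$ for some $k$ if and only if the tangent bundle $TX$ is stably trivial. If $TX$ is trivial and $n\ge2$, one can take $k=6n^2+9n+5$.
\end{theorem}

Let us fix the terminology. An {\em algebraic manifold} is a smooth connected complex algebraic variety. A morphism (regular map) of algebraic manifolds is a {\em submersion} if its differential is surjective at every point, and it is {\em \'etale} if its differential is bijective at every point. An \'etale morphism $\C^n\to\C^n$ has constant Jacobian and is called a {\em Keller map}. Vector bundles and their isomorphisms are algebraic unless we say otherwise, and $\one^j$ is the trivial bundle of rank $j$. Two bundles $\cE,\cE'$ are {\em stably isomorphic} if $\cE\oplus\one^i\cong\cE'\oplus\one^j$ for some $i,j\ge0$.

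\begin{definition}
An algebraic manifold $Z$ is {\em flexible} if each of its tangent spaces is spanned by the velocity fields of algebraic actions of $(\C,+)$ on $Z$.
\end{definition}

This notion is due to Arzhantsev, Flenner, Kaliman, Kutzschebauch and Zaidenberg \cite{AFKKZ}; we do not require $Z$ to be affine. Examples are the homogeneous spaces of $SL_r(\C)$, such as projective spaces and Grassmannians, and the complements in $\C^n$ of algebraic subsets of codimension at least two \cite{Gromov,Winkelmann}.

\begin{theorem}
\label{th:mainbis}
Let $f\colon X\to Z$ be a morphism from an affine algebraic manifold to a flexible manifold. The following conditions are equivalent.
\begin{itemize}
\item[\rm (a)] The bundles $TX$ and $f^*TZ$ are stably isomorphic.
\item[\rm (b)] There is an \'etale morphism $F\colon X\times\C^k\to Z\times\C^l$, for some $k$ and $l$, whose first component equals $f$ on $X\times\{0\}$.
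\end{itemize}
If they hold, one can use every $k$ above a bound depending only on $\dim X$ and $\dim Z$.

Moreover, given an isomorphism $\theta\colon TX\oplus\one^i\to f^*TZ\oplus\one^j$, one can choose $k$ and $F$ such that the differential of $F$ along $X\times\{0\}$ is joined to $\theta\oplus\Id$ by an algebraic family of isomorphisms parametrized by $\C$.
\end{theorem}

There is also an approximation theorem. By Anders\'en and Lempert \cite{Andersen,AL}, an injective holomorphic map with Jacobian one from a convex domain in $\C^n$ onto a Runge domain is a limit of polynomial automorphisms. The approximation of noninjective local biholomorphisms by entire ones is Problem 2 in \cite{F:Acta}, where a possible link between its constant Jacobian version and the Jacobian problem is mentioned. After adding variables, we obtain polynomial approximation of all maps with Jacobian one.

\begin{theorem}
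\label{th:Keller}
Let $n\ge2$ and $k=4n^2+5n+3$. If $f\colon\Omega\to\C^n$ is a holomorphic map with Jacobian one on a convex domain $\Omega\subset\C^n$, then the map $(z,v)\mapsto(f(z),v)$ is a limit, uniformly on compacts in $\Omega\times\C^k$, of polynomial maps $\C^{n+k}\to\C^{n+k}$ with Jacobian one.
\end{theorem}

This applies, for instance, to the map $(e^{z_1},z_2e^{-z_1})$, which has infinite fibers. If $f$ is any local biholomorphism on $\Omega$, it applies to $(f(z),w/\det df_z)$ on $\Omega\times\C$. A version on parallelizable affine manifolds is given by Theorem \ref{th:Runge}.

For a single function no additional variables are needed. The next result is a polynomial analogue of \cite[Theorem 2.1]{F:Acta} and of the main theorem of \cite{F:spaces}.

\begin{theorem}
\label{th:poly}
Let $n\ge3$, let $K\subset\C^n$ be a compact polynomially convex set, and let $f$ be a holomorphic function near $K$ whose critical locus is a finite, possibly empty, set $P\subset K$. Given $\epsilon>0$ and $r\in\N$, there is a polynomial $q$ such that $\Crit(q)=P$, $|q-f|<\epsilon$ on $K$, and $q-f$ vanishes to order $r$ on $P$.
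\end{theorem}

Algebraic approximation theorems for maps to flexible manifolds, with no condition on the differential, were proved in \cite{F:flex}; see \cite{LT} for their limitations. Kusakabe's jet transversality theorem \cite{Kusakabe} gives the rank conditions which hold by general position. To our knowledge, Theorem \ref{th:main} is new already for the punctured elliptic curve.

Two difficulties prevent us from following the holomorphic theory.
\begin{itemize}
\item[\rm (i)] In \cite{F:Acta}, degeneracy loci are removed by precomposing with Fatou--Bieberbach maps. Such maps are never polynomial.
\item[\rm (ii)] A general map between manifolds of equal dimension is branched along a hypersurface, and no dominant polynomial map of $\C^n$ omits a hypersurface.
\end{itemize}
To deal with (i) we use the counterexample to the Jacobian conjecture announced by Alp\"oge \cite{Alpoge} in July 2026. From it we obtain a Keller map of $\C^3$ which omits a line (Proposition \ref{prop:line}). All required properties of the counterexample are verified in \S\ref{sec:Keller}. To deal with (ii) we use the following consequence of the implicit function theorem.

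\smallskip
\noindent{\em (*) Let $V$ be a finite dimensional space of sections of a vector bundle of rank $\dim Y$ over a manifold $Y$. The pairs $(y,h)$, where $y$ is a nondegenerate zero of $h\in V$, form a manifold which is \'etale over $V$.}
\smallskip

For cubics on $\P^1$, this is the known geometric explanation of the counterexample; see \cite{Tao}. We apply (*) to $Y=X\times\P^1$. For a suitable $V$ the resulting manifold is a product $X\times W$, where $W$ depends only on the dimensions involved. Up to a finite covering, $W$ is built from $\C^2\setminus\{0\}$, a special linear group and an affine space. The Keller map omitting a line then gives an \'etale morphism $\C^k\to W\times\C$. This is carried out in \S\ref{sec:tube}, and in \S\ref{sec:affine} it leads to the following relative form of Theorem \ref{th:main}.

\begin{theorem}
\label{th:relative}
Let $\pi\colon X\to S$ be a submersion of algebraic manifolds, with $X$ affine, and assume that $T_\pi=\ker d\pi$ is stably trivial of rank $n$. For every $k$ above a bound depending only on $\dim X$ there is a morphism $G\colon X\times\C^k\to\C^{n+k}$ such that
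\[
	X\times\C^k\to S\times\C^{n+k},\qquad (x,v)\mapsto(\pi(x),G(x,v)),
\]
is \'etale. If $T_\pi$ is trivial, $n\ge2$, and $X$ is a closed algebraic submanifold of $\C^m$, one can take
\begin{equation}\label{eq:k}
	k=(n+1)(2n+2m+1)+2.
\end{equation}
\end{theorem}

The main theorems follow from this result and from Proposition \ref{prop:submersion}, which extends a morphism with flexible target to a submersion on a cylinder.

\smallskip
\noindent{\em Proof of Theorems \ref{th:main} and \ref{th:mainbis}.}
The conditions on the tangent bundle are necessary, as one sees by restricting the differential to $X\times\{0\}$. The rest of Theorem \ref{th:main} is Theorem \ref{th:relative} with $S$ a point, since $X$ embeds in $\C^{2n+1}$ (Lemma \ref{lem:shear}).

Assume condition (a) of Theorem \ref{th:mainbis}. Proposition \ref{prop:submersion} gives a submersion $\pi\colon X\times\C^m\to Z$ extending $f$, where $m=2(\dim X+\dim Z)+1$, such that $\pi^*TZ$ is isomorphic to the pullback of $f^*TZ$. On an affine manifold, exact sequences of vector bundles split and every bundle is a summand of a trivial one. Hence $T_\pi\oplus\pi^*TZ\cong T(X\times\C^m)$, and (a) implies that $T_\pi$ is stably trivial. Theorem \ref{th:relative} now gives (b), with the stated bound on $k$.

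For the last assertion take $k\ge i$. Along $X\times\{0\}$ we have $dF=B\circ(\theta\oplus\Id)$ for an automorphism $B$ of $\cE=f^*TZ\oplus\one^l$. Choose $\cE'$ with $\cE\oplus\cE'=\one^c$, and regard $C=B^{-1}\oplus\Id_{\cE'}$ as a morphism $X\to GL_c(\C)$. The map $(x,v,w)\mapsto(F(x,v),C(x)w)$ is \'etale, and its differential along $X\times\{0\}$ is
\[
	(B\oplus B^{-1}\oplus\Id_{\cE'})\circ(\theta\oplus\Id).
\]
By Whitehead's lemma, $B\oplus B^{-1}$ is a product of block triangular automorphisms with identity diagonal blocks. Multiplying their off-diagonal blocks by $t\in\C$ gives the required family.
\qed\smallskip

We record some consequences. A closed complex submanifold of $\C^M$ has a small holomorphic tubular neighborhood, by Docquier and Grauert \cite{DG}. For algebraic submanifolds of codimension at least two, Forstneri\v c and Wold \cite{FW} embedded the entire normal bundle holomorphically in $\C^M$. An algebraic tube cannot in general be injective, since the submanifold would then be stably rational. In large codimension it can be \'etale; the proof is given in \S\ref{sec:affine}.

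\begin{corollary}
\label{cor:tube}
For every $n$ there is a number $M(n)$ with the following property. If $X\subset\C^M$ is a closed algebraic submanifold of dimension $n$ and $M\ge M(n)$, then the inclusion of $X$ extends to an \'etale morphism from the total space of its normal bundle to $\C^M$.
\end{corollary}

Every quasi-projective manifold is the base of a bundle of affine spaces with affine total space \cite{Jouanolou}. Applying Corollary \ref{cor:tube} to this total space gives the following.

\begin{corollary}
For every quasi-projective manifold $Y$ there is an affine manifold $X$, \'etale over some $\C^M$, and a morphism $X\to Y$ which is a composition of two bundles of affine spaces, hence a homotopy equivalence.
\end{corollary}

Taking for $X$ a point in Theorem \ref{th:mainbis}, we get \'etale maps in the other direction.

\begin{corollary}
For every flexible manifold $Z$ there is an \'etale morphism $\C^k\to Z\times\C^l$ for some $k$ and $l$. In particular, if $\Sigma\subset\C^n$ is an algebraic subset of codimension at least two, then some Keller map of $\C^{n+l}$ omits $\Sigma\times\C^l$, with $l$ depending only on $n$.
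\end{corollary}

\begin{example}
A smooth complete intersection in $\C^M$ has trivial normal bundle, so it satisfies the hypothesis of Theorem \ref{th:main}. This includes the punctured elliptic curve and the spheres $\{z_0^2+\cdots+z_n^2=1\}$, $n\ge2$. None of these admits an \'etale morphism $(f_1,\ldots,f_n)$ to the affine space of the same dimension (cf.\ \cite[\S2.6]{F:Acta}). Indeed, their invertible regular functions are constant, so the exact form $df_1\wedge\cdots\wedge df_n$ would be a nonzero constant multiple of the standard volume form, which has a nonzero period. Thus the factor $\C^k$ cannot be dropped from Theorem \ref{th:main}.
\qed\end{example}

Our values of $k$ grow quadratically with the dimension, and we do not expect them to be optimal.

\begin{problem}
Can $k$ be chosen independent of $n$ in Theorems \ref{th:main} and \ref{th:Keller}? Does Theorem \ref{th:Keller} hold with $k=0$ when $n\ge3$?
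\end{problem}

\begin{problem}
Does Theorem \ref{th:poly} hold for $n=2$? It clearly fails for $n=1$.
\end{problem}

\section{Keller maps which omit a line}
\label{sec:Keller}

The map of \cite{Alpoge} is $E=(a,b,c)\colon\C^3\to\C^3$, where
\begin{equation}\label{eq:E}
\begin{aligned}
	a&=(1+xy)^3z+y^2(1+xy)(4+3xy),\\
	b&=y+3x(1+xy)^2z+3xy^2(4+3xy),\\
	c&=2x-3x^2y-x^3z.
\end{aligned}
\end{equation}
The following properties come from its description by roots of cubics (cf.\ \cite{Tao}), and we claim no novelty for them.

\begin{lemma}\label{lem:E}
The map $E$ has Jacobian $-2$, and it omits the curve
\[
	\Gamma=\bigl\{\bigl(s^2/3,\,2s,\,2/(3s)\bigr)\colon s\in\C^*\bigr\}.
\]
The preimage of the line $\{a=b=0\}$ is the line $\{y=z=0\}$.
\end{lemma}

\begin{proof}
On $\{x\ne0\}$ put $t=y+1/x$. Then $(x,t,c)$ are coordinates on this set, with Jacobian $-x^3$ relative to $(x,y,z)$. Using the identity $(1+w)^2(2-3w)=2+w-4w^2-3w^3$ with $w=xy$, we get
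\begin{equation}\label{eq:ab}
	a=\frac{t}{x}+t^2-ct^3,\qquad b=\frac2x+4t-3ct^2.
\end{equation}
The Jacobian of $(a,b,c)$ relative to $(x,t,c)$ is therefore
\[
	-\frac{t}{x^2}(4-6ct)+\frac{2}{x^2}\Bigl(\frac1x+2t-3ct^2\Bigr)=\frac{2}{x^3},
\]
which proves the first claim.

To a point $(a,b,c)$ we associate the polynomial $\Pi(T)=cT^3-2T^2+bT-2a$. If $(a,b,c)=E(x,y,z)$ with $x\ne0$, then (\ref{eq:ab}) gives
\begin{equation}\label{eq:root}
	\Pi(t)=0,\qquad \Pi'(t)=2/x\ne0.
\end{equation}
On the remaining plane we have
\begin{equation}\label{eq:plane}
	E(0,y,z)=(z+4y^2,y,0).
\end{equation}
At a point of $\Gamma$ we have $c\ne0$ and $\Pi(T)=c(T-s)^3$, so this point has no preimage.

Finally, let $a=b=0$. If $x=0$, then $y=z=0$ by (\ref{eq:plane}). Otherwise $t$ is a simple root of $T^2(cT-2)$, so $ct=2$ and $2/x=\Pi'(t)=2t$. Thus $y=0$, and then $z=a=0$. Conversely, $E(x,0,0)=(0,0,2x)$.
\end{proof}

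Applying $E$ twice, we can omit a tangent line of $\Gamma$.

\begin{proposition}\label{prop:line}
For every $m\ge3$ there is an \'etale morphism
\[
	\kappa\colon\C^m\to(\C^2\setminus\{0\})\times\C^{m-2}.
\]
\end{proposition}

\begin{proof}
It suffices to find a Keller map of $\C^3$ which omits the affine line
\[
	\Lambda=\{(1-c,\,4-3c,\,c)\colon c\in\C\}.
\]
On $\Lambda$ we have $\Pi(T)=(T-1)^2(cT+2c-2)$. Suppose that $E(x,y,z)\in\Lambda$ and $x\ne0$. By (\ref{eq:root}),
\[
	t\ne1,\qquad c(t+2)=2,\qquad c(t-1)^2=2/x.
\]
Put $\rho=(t+2)/(t-1)\in\C\setminus\{0,1\}$, so that $c=2(\rho-1)/(3\rho)$. Solving for $x$, then for $y=t-1/x$, and then for $z=(2x-3x^2y-c)/x^3$, we find
\begin{equation}\label{eq:curve}
	x=\frac{\rho(\rho-1)}{3},\qquad y=1+\frac3\rho,\qquad z=\zeta(1/\rho),
\end{equation}
where $\zeta(\eta)=-9(\eta^2+4\eta^3+2\eta^4)$. By (\ref{eq:plane}), the only point of $E^{-1}(\Lambda)$ with $x=0$ is $(0,4,-63)$, and it is given by (\ref{eq:curve}) with $\rho=1$. Hence $E^{-1}(\Lambda)$ lies in the curve $\Gamma'$ parametrized by (\ref{eq:curve}) with $\rho\in\C^*$.

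The functions
\[
	\eta=\frac{y-1}{3},\qquad \xi=z-\zeta(\eta)+1+3x\eta,\qquad \chi=x-\frac{\xi(\xi-1)}{3}
\]
arise by successive triangular substitutions, so they form a polynomial coordinate system on $\C^3$. On $\Gamma'$ we have $(\xi,\eta,\chi)=(\rho,1/\rho,0)$. Likewise, the coordinates $(b/2,\,3c/2,\,a-b^2/12)$ equal $(s,1/s,0)$ on $\Gamma$. There is thus a polynomial automorphism $\Phi$ of $\C^3$ with $\Phi(\Gamma)=\Gamma'$. By Lemma \ref{lem:E} the map $\Phi\circ E$ omits $\Gamma'$, and so the Keller map $E\circ\Phi\circ E$ omits $\Lambda$.
\end{proof}

The first two components of $\kappa$ have no common zero. By the Nullstellensatz, they form the first column of a polynomial matrix with values in $SL_2(\C)$.

\begin{lemma}\label{lem:SL}
For every $r\ge1$ there is an \'etale morphism $\C^{r^2}\to SL_r(\C)\times\C$.
\end{lemma}

\begin{proof}
The case $r=1$ is trivial. For $r\ge2$, the first column map $SL_r(\C)\to\C^r\setminus\{0\}$ is a principal bundle whose group is isomorphic, as a variety, to $SL_{r-1}(\C)\times\C^{r-1}$. Take $\kappa$ from Proposition \ref{prop:line} with $m=r+1$, and view it as an \'etale morphism to $(\C^r\setminus\{0\})\times\C$. The column $(\kappa_1,\ldots,\kappa_r)$ can be completed to a polynomial matrix in $SL_r(\C)$ which is block lower triangular, with the above $2\times2$ matrix and the identity as diagonal blocks. The pullback of the bundle by $\kappa$ is therefore trivial, and base change gives an \'etale morphism
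\[
	\C^{r+1}\times SL_{r-1}(\C)\times\C^{r-1}\to SL_r(\C)\times\C.
\]
Its source is $(SL_{r-1}(\C)\times\C)\times\C^{2r-1}$, and we conclude by induction.
\end{proof}

To move a given subvariety into the omitted set we shall use a standard argument; compare \cite{Kaliman,Srinivas}.

\begin{lemma}\label{lem:shear}
Let $X$ be an affine algebraic manifold, possibly a point, and let $\Sigma\subset X\times\C^m$ be a smooth closed algebraic subset whose components have dimension at most $s$. Assume that $1\le j\le m-2s-1$. In general linear coordinates $v=(v',v'')\in\C^j\times\C^{m-j}$, the projection $(x,v)\mapsto(x,v'')$ restricts to a closed embedding of $\Sigma$. Consequently, for every morphism $\beta\colon\Sigma\to\C^j$ there is an algebraic automorphism
\[
	(x,v',v'')\mapsto(x,\,v'+\psi(x,v''),\,v'')
\]
whose middle component equals $\beta$ on $\Sigma$.
\end{lemma}

\begin{proof}
Embed $X$ in an affine space. The directions of the secants and tangents of $\Sigma$, together with its points at infinity, form a constructible set of dimension at most $2s$. A general $(j-1)$-plane in the space $\P^{m-1}$ of directions of $\C^m$ misses this set. The corresponding projection is proper, injective and immersive on $\Sigma$, so it is a closed embedding. Take for $\psi$ a regular extension of $\beta-v'$ from the image of $\Sigma$.
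\end{proof}

\section{A universal tube for framed immersions}
\label{sec:tube}

In this section we construct one polynomial formula which turns every framed immersion into an equidimensional immersion. Having a fixed formula is what makes approximation possible. We fix integers $N\ge n\ge2$ and set
\[
	k=(n+1)(2N+1)+2.
\]

\begin{definition}
A {\em framed immersion} of an $n$-dimensional complex manifold $Y$ in $\C^N$ is a pair of holomorphic maps $g\colon Y\to\C^N$ and $A\colon Y\to GL_N(\C)$ such that $A(y)\circ dg_y$ maps $T_yY$ isomorphically onto $\C^n\times\{0\}$ for every $y\in Y$.
\end{definition}

\begin{theorem}\label{th:tube}
There is a morphism $\Theta\colon\C^N\times GL_N(\C)\times\C^k\to\C^{n+k}$, affine linear in the first variable, such that for every framed immersion $(g,A)$ of an $n$-dimensional complex manifold $Y$ in $\C^N$ the map
\[
	Y\times\C^k\to\C^{n+k},\qquad (y,v)\mapsto\Theta(g(y),A(y),v),
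\]
is locally biholomorphic.
\end{theorem}

Let $V$ be the vector space of pairs $H=(H_0,H_1)$ of affine linear maps $\C^N\to\C^{n+1}$. Its dimension is $2(n+1)(N+1)=n+k-1$. For $t=(t_0,t_1)\in\C^2$ we write $H_t=t_0H_0+t_1H_1$.

Suppose that $t\ne0$ and $H_t(0)=0$. Choose $s\in\C^2$ with $\det(t,s)=1$, and consider the square matrix with columns
\begin{equation}\label{eq:M}
	M(t,H)=\Bigl(\frac{\di H_t}{\di z_1},\ldots,\frac{\di H_t}{\di z_n},\,H_s(0)\Bigr).
\end{equation}
It does not depend on $s$, since $s$ is unique up to adding a multiple of $t$. Replacing $t$ by $\lambda t$ replaces $s$ by $s/\lambda$, and hence
\begin{equation}\label{eq:weight}
	\det M(\lambda t,H)=\lambda^{n-1}\det M(t,H),\qquad\lambda\in\C^*.
\end{equation}
We may therefore define
\[
	W=\{([t],H)\in\P^1\times V\colon H_t(0)=0,\ \det M(t,H)\ne0\}.
\]
This is a Zariski open subset of a vector bundle over $\P^1$, so it is an algebraic manifold.

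\begin{lemma}\label{lem:W}
There is an \'etale morphism $\C^k\to W\times\C$.
\end{lemma}

\begin{proof}
Set
\[
	\wt W=\{(t,H)\in(\C^2\setminus\{0\})\times V\colon H_t(0)=0,\ \det M(t,H)=1\}.
\]
By (\ref{eq:weight}), the projection $\wt W\to W$ is obtained locally by extracting an $(n-1)$-th root of a nowhere vanishing function. Since $n\ge2$, it is \'etale.

Let $\kappa\colon\C^3\to(\C^2\setminus\{0\})\times\C$ be given by Proposition \ref{prop:line}. Write $\kappa(p)=(t(p),\kappa_3(p))$, and choose a polynomial map $s\colon\C^3\to\C^2$ with $\det(t(p),s(p))=1$. Put
\[
	Q=\{(p,H)\in\C^3\times V\colon (t(p),H)\in\wt W\}.
\]
The map $Q\to\wt W\times\C$, $(p,H)\mapsto(t(p),H,\kappa_3(p))$, is a base change of $\kappa$, so it is \'etale.

The substitution $(p,H)\mapsto(p,H_{t(p)},H_{s(p)})$ is an automorphism of $\C^3\times V$. In the new coordinates, $Q$ is defined by two conditions: the constant term of $H_{t(p)}$ vanishes, and the matrix (\ref{eq:M}) lies in $SL_{n+1}(\C)$. The other $N-n$ columns of the linear part of $H_{t(p)}$, and all $N$ columns of the linear part of $H_{s(p)}$, are free. Thus
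\[
	Q\cong\C^3\times SL_{n+1}(\C)\times\C^{(n+1)(2N-n)}.
\]
This manifold has dimension $k$, and Lemma \ref{lem:SL} gives an \'etale morphism $\C^k\to Q$. The composition $\C^k\to Q\to\wt W\times\C\to W\times\C$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:tube}]
Write the morphism of Lemma \ref{lem:W} as $v\mapsto([t^v],H^v,\omega(v))$. For $p\in\C^N$ and $A\in GL_N(\C)$ let $\alpha_{p,A}(z)=A(z-p)$. We define
\[
	\Theta(p,A,v)=\bigl(H^v\circ\alpha_{p,A},\,\omega(v)\bigr)\in V\times\C\cong\C^{n+k},
\]
where both members of the pair $H^v$ are composed with $\alpha_{p,A}$. This is a morphism, and it is affine linear in $p$.

Let $(g,A)$ be a framed immersion of $Y$. Every $H\in V$ defines a holomorphic section
\[
	h_H(y,t)=H_t(g(y))
\]
of the pullback of $\cO_{\P^1}(1)^{\oplus(n+1)}$ to the $(n+1)$-dimensional manifold $Y\times\P^1$. Let $U\subset Y\times\P^1\times V$ be the set of triples $(y,[t],H)$ such that $(y,[t])$ is a nondegenerate zero of $h_H$. Locally, $U$ is given by $n+1$ holomorphic equations whose Jacobian matrix in the variables $(y,[t])$ is invertible. Hence $U$ is a complex submanifold, and the projection $U\to V$ is locally biholomorphic.

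Fix $y\in Y$, put $\alpha_y=\alpha_{g(y),A(y)}$, and consider the section associated with $H\circ\alpha_y$, that is,
\[
	(y',t')\mapsto H_{t'}\bigl(A(y)(g(y')-g(y))\bigr).
\]
It vanishes at $(y,[t])$ if and only if $H_t(0)=0$. Suppose that this holds. By the definition of a framed immersion, the derivative in $y'$ maps $T_yY$ onto the span of the first $n$ columns of (\ref{eq:M}). The derivative along $\P^1$, in the local parameter $\mu\mapsto[t+\mu s]$, is the last column. So the zero is nondegenerate precisely when $([t],H)\in W$. Therefore
\[
	Y\times W\to U,\qquad (y,[t],H)\mapsto(y,[t],H\circ\alpha_y),
\]
is biholomorphic, its inverse being given by composition with $\alpha_y^{-1}$. The map in the theorem is the composition of the locally biholomorphic maps
\[
	Y\times\C^k\to Y\times W\times\C\to U\times\C\to V\times\C. \qedhere
\]
\end{proof}

\begin{remark}
Without the factor $\P^1$, the same construction would give for $W$ the product of $GL_n(\C)$ and an affine space. The determinant is a nonconstant invertible function on this product, so no morphism from an affine space to it is dominant. The effect of $\P^1$ is the weight in (\ref{eq:weight}), which makes the determinant a section of a nontrivial line bundle.
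\qed\end{remark}

\section{\'Etale maps to affine spaces}
\label{sec:affine}

We now prove Theorems \ref{th:relative} and \ref{th:Keller} and Corollary \ref{cor:tube}. Both theorems use the following construction of framed immersions.

Let $\pi\colon X\to S$ be a submersion, $e\colon X\to\C^m$ a closed algebraic embedding, and $\theta\colon T_\pi\to\one^n$ an isomorphism. For a map $p$ to $\C^j$, let $Dp$ be the $j\times n$ matrix function defined by $dp|_{T_\pi}=Dp\cdot\theta$. The matrix $B=De$ has rank $n$ everywhere. Since $X$ is affine, there is a matrix $B'$ of regular functions with $B'B=I$. Given morphisms $p\colon X\to\C^n$ and $C\colon X\to SL_n(\C)$ and a number $\epsilon>0$, we put
\begin{equation}\label{eq:frame}
	g=(p,\epsilon e),\qquad
	A=\begin{pmatrix} I&0\\ -\epsilon BC^{-1}&I\end{pmatrix}
	\begin{pmatrix} I&\epsilon^{-1}(C-Dp)B'\\ 0&I\end{pmatrix}.
\end{equation}
These maps are regular, and
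\[
	A\cdot Dg=\begin{pmatrix} I&0\\ -\epsilon BC^{-1}&I\end{pmatrix}
	\begin{pmatrix} C\\ \epsilon B\end{pmatrix}=\begin{pmatrix} C\\0\end{pmatrix}.
\]
Thus $(g,A)$ restricts to a framed immersion in $\C^{n+m}$ of every fiber of $\pi$.

\begin{proof}[Proof of Theorem \ref{th:relative}]
Assume first that $T_\pi$ is trivial and $n\ge2$. Use (\ref{eq:frame}) with $p=0$, $C=I$ and $\epsilon=1$, and let $\Theta$ be given by Theorem \ref{th:tube} with $N=n+m$. Then $k$ is the number (\ref{eq:k}). The morphism $G(x,v)=\Theta(g(x),A(x),v)$ is locally biholomorphic on every fiber of the submersion $(x,v)\mapsto\pi(x)$. Hence $(\pi,G)$ is \'etale.

In general, set $j=\dim X+2$. By Bass's cancellation theorem \cite{Bass}, a stably trivial bundle of rank greater than $\dim X$ on an affine variety $X$ is trivial. So $T_\pi\oplus\one^j$ is trivial, and the first case applies to the submersion $X\times\C^j\to S$. By Lemma \ref{lem:shear}, the manifold $X\times\C^j$ embeds in an affine space whose dimension depends only on $\dim X$. This gives a value of $k$ bounded in terms of $\dim X$. Taking products with identity maps gives all larger values.
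\end{proof}

\begin{theorem}\label{th:Runge}
Let $X\subset\C^m$ be a closed algebraic submanifold of dimension $n\ge2$, let $\theta\colon TX\to\one^n$ be an isomorphism, and let $k$ be the number (\ref{eq:k}). Let $f\colon\Omega\to\C^n$ be a holomorphic map on an open neighborhood $\Omega$ of a compact holomorphically convex set $K\subset X$. Assume that $df=C_0\cdot\theta$ for a null-homotopic map $C_0\colon\Omega\to SL_n(\C)$. Then $f\times\Id$ is a limit, uniformly on compacts in $K\times\C^k$, of \'etale morphisms $X\times\C^k\to\C^{n+k}$.
\end{theorem}

\begin{proof}
We may assume that $\Omega$ is Stein. Choose a compact holomorphically convex set $K'\subset X$ which is contained in $\Omega$ and contains $K$ in its interior. By the Oka--Weil theorem, holomorphic functions near $K'$ are uniform limits on $K'$ of regular functions on $X$.

We first approximate $C_0$. By Grauert's Oka principle \cite{Grauert}, it is homotopic to the constant map $I$ through holomorphic maps $\Omega\to SL_n(\C)$. Subdividing the homotopy, we write $C_0$ as a finite product of holomorphic maps which are close to $I$ near $K'$. Choose a basis $\{\xi_j\}$ of $\mathfrak{sl}_n(\C)$ consisting of nilpotent matrices. The map $(\tau_j)\mapsto\prod_j\exp(\tau_j\xi_j)$ is polynomial, and it is biholomorphic near $0$. Hence each factor has the form $\prod_j\exp(\tau_j(x)\xi_j)$, with functions $\tau_j$ holomorphic near $K'$. Approximating these functions, we see that $C_0$ is a uniform limit on $K'$ of morphisms $X\to SL_n(\C)$.

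We use (\ref{eq:frame}) with $S$ a point. Since $Df=C_0$, for every $\epsilon>0$ there are morphisms $p\colon X\to\C^n$ and $C\colon X\to SL_n(\C)$ with
\[
	\|p-f\|_K<\epsilon,\qquad \|C-Dp\|_K<\epsilon^2,\qquad \|C-C_0\|_K<\epsilon.
\]
Denote the resulting framed immersion by $(g_\epsilon,A_\epsilon)$. As $\epsilon\to0$ we have $g_\epsilon\to(f,0)$ and $A_\epsilon\to I$ uniformly on $K$. By Theorem \ref{th:tube} the morphisms $G_\epsilon(x,v)=\Theta(g_\epsilon(x),A_\epsilon(x),v)$ are \'etale. Uniformly on compacts in $K\times\C^k$ they satisfy
\begin{equation}\label{eq:limit}
	\lim_{\epsilon\to0}G_\epsilon(x,v)=\Psi(f(x),v),\quad\text{where }\Psi(y,v)=\Theta((y,0),I,v).
\end{equation}

It remains to remove $\Psi$. By Theorem \ref{th:tube}, applied to $Y=\C^n$, it is a Keller map of $\C^{n+k}$. The map $y\mapsto\Psi(y,0)$ is an affine linear immersion, so after an affine change of coordinates in the target we have $\Psi(y,0)=(y,0)$. Let $\sigma_\delta(y,v)=(y,\delta v)$. Uniformly on compacts,
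\begin{equation}\label{eq:rescale}
	\lim_{\delta\to0}\sigma_\delta^{-1}\circ\Psi\circ\sigma_\delta=\Psi_0,\qquad\Psi_0(y,v)=(y,\Xi(y)v),
\end{equation}
where $\Xi(y)$ is the derivative in $v$, at $(y,0)$, of the last $k$ components of $\Psi$. The determinant of $\Xi$ is the Jacobian of $\Psi$, a nonzero constant. Hence $\Psi_0$ is a polynomial automorphism, and the morphisms
\[
	(x,v)\mapsto\Psi_0^{-1}\circ\sigma_\delta^{-1}\circ G_\epsilon(x,\delta v)
\]
are \'etale. Given a compact subset of $K\times\C^k$, choose first $\delta>0$ and then $\epsilon>0$ small. By (\ref{eq:rescale}) and (\ref{eq:limit}), the last map is then as close to $f\times\Id$ on this subset as we wish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:Keller}]
Apply Theorem \ref{th:Runge} with $X=\C^n$, $m=n$ and $\theta=dz$ to the members of an exhaustion of $\Omega$ by compact convex sets. The map $df\colon\Omega\to SL_n(\C)$ is null-homotopic since $\Omega$ is contractible, and (\ref{eq:k}) equals $4n^2+5n+3$. We obtain Keller maps converging to $f\times\Id$ on compacts in $\Omega\times\C^k$. Their Jacobians are constants tending to $1$. Dividing one component by the Jacobian completes the proof.
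\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:tube}]
Put $N=2n+1$. By Lemma \ref{lem:shear} we may assume, after a polynomial automorphism of $\C^M$, that $X\subset\C^N\times\{0\}$. Let $\nu$ be the normal bundle of $X$ in $\C^N$. Its total space is an affine manifold of dimension $N$ whose tangent bundle is the pullback of $TX\oplus\nu\cong\one^N$. If $k=M-2N$ exceeds a bound depending only on $n$, Theorem \ref{th:relative} gives an \'etale morphism $G\colon\nu\times\C^k\to\C^{N+k}$. Extend $x\mapsto G(0_x,0)$ from $X$ to a polynomial map $G_0$ on $\C^N$, and consider
\[
	\nu\times\C^k\times\C^N\to\C^M,\qquad
	(\xi,v,w)\mapsto\bigl(x+w,\ G(\xi,v)-G_0(x+w)\bigr),\quad \xi\in\nu_x.
\]
Up to automorphisms of the source and the target, this is $G\times\Id$, so it is \'etale. It is defined on the vector bundle $\nu\oplus\one^{k+N}$, and on the zero section it is the inclusion of $X$. Its differential along the zero section therefore identifies this bundle with the normal bundle of $X$ in $\C^M$.
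\end{proof}

\section{Submersions to flexible manifolds}
\label{sec:flexible}

The following result completes the proof of Theorem \ref{th:mainbis}. We first make the critical locus smooth and small, by a transversality argument of the kind used in \cite{AFKKZ,Kusakabe}. We then remove it as in \cite{F:Acta,F:submersions}, with a Keller map in place of a Fatou--Bieberbach map.

\begin{proposition}\label{prop:submersion}
Let $f\colon X\to Z$ be a morphism from an affine manifold of dimension $n$ to a flexible manifold of dimension $d$, and let $m=2(n+d)+1$. There is a submersion $\pi\colon X\times\C^m\to Z$ such that $\pi(\cdot,0)=f$ and $\pi^*TZ$ is isomorphic to the pullback of $f^*TZ$.
\end{proposition}

\begin{proof}
We may assume that $d\ge1$. Since $Z$ is Noetherian, there are finitely many algebraic flows $\phi^1,\ldots,\phi^L$ whose velocity fields span $TZ$. For $t\in\C^L$ let $\phi_t=\phi^L_{t_L}\circ\cdots\circ\phi^1_{t_1}$, and define
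\[
	s_r\colon X\times(\C^L)^r\to Z,\qquad
	s_r(x,t^1,\ldots,t^r)=\phi_{t^r}\circ\cdots\circ\phi_{t^1}(f(x)).
\]
Let $\cB_r$ be the closed algebraic set where the derivative of $s_r$ in $(t^1,\ldots,t^r)$ is not surjective, and let $\cB_0=X$. As $\phi_{t^r}$ is an automorphism, we have $\cB_r\subset\cB_{r-1}\times\C^L$. Also, $\cB_r$ misses $\{t^r=0\}$, so it contains no irreducible component of $\cB_{r-1}\times\C^L$. By induction, $\cB_r$ has codimension at least $r$. We fix $r=n+m+1$.

Let $\cT$ be the vector space of polynomial maps $\tau\colon\C^m\to(\C^L)^r$ of degree at most two with $\tau(0)=0$. For $v\ne0$ the linear map $\tau\mapsto(\tau(v),d\tau_v)$ is surjective; to see this, multiply affine maps by a linear form which does not vanish at $v$. The map $\tau\mapsto d\tau_0$ is surjective too. Set
\[
	\pi_\tau(x,v)=s_r(x,\tau(v)),\qquad
	\cU=\{(x,v,\tau)\colon (x,\tau(v))\notin\cB_r\}.
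\]
The complement of $\cU$ in $X\times\C^m\times\cT$ lies in $\{v\ne0\}$, where $(x,v,\tau)\mapsto(x,\tau(v))$ is a submersion. So it has codimension greater than $n+m$, and $X\times\C^m\times\{\tau\}\subset\cU$ for general $\tau$.

At a point of $\cU$, the linear map $\di_v\pi_\tau(x,v)$ can be varied arbitrarily by changing $d\tau_v$ and keeping $\tau(v)$ fixed. Hence the subset of $\cU$ where it has corank $j$ is a submanifold of codimension $j(m-d+j)$. The same holds within $\{v=0\}$. We apply generic smoothness to the projections of these submanifolds to $\cT$, and note that
\[
	2(m-d+2)>n+m,\qquad m-d+1>n.
\]
For general $\tau$ the corank is therefore at most one everywhere, and it is zero on $X\times\{0\}$. Moreover, the closed set $\Sigma\subset X\times\C^m$ where $\di_v\pi_\tau$ is not surjective is empty or smooth of dimension $n+d-1$. Fix such a $\tau$.

Lemma \ref{lem:shear} applies to the disjoint union $\Sigma\cup(X\times\{0\})$ with $s=n+d-1$ and $j=2$. In the coordinates $(v',v'')$ of that lemma, let $\kappa$ be a Keller map of $\C^m$ which omits $\{v'=0\}$ (Proposition \ref{prop:line}). Translating its last components, we may assume that $\kappa(0)=(b,0)$ for some $b\in\C^2$. Let $\Phi$ be the automorphism given by the lemma for the map $\beta$ which equals $0$ on $\Sigma$ and $b$ on $X\times\{0\}$. The \'etale morphism $\Phi^{-1}\circ(\Id\times\kappa)$ of $X\times\C^m$ preserves $x$, fixes $X\times\{0\}$ pointwise, and omits $\Sigma$. Thus
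\[
	\pi=\pi_\tau\circ\Phi^{-1}\circ(\Id\times\kappa)
\]
is a submersion with $\pi(\cdot,0)=f$. The point $\pi(x,v)$ is the image of $f(x)$ under an automorphism of $Z$ depending algebraically on $(x,v)$. The differentials of these automorphisms give the required isomorphism of bundles.
\end{proof}

\section{Polynomials with a prescribed critical locus}
\label{sec:poly}

In this section we prove Theorem \ref{th:poly}. We follow the proof of \cite[Theorem 3.1]{F:Acta}, again replacing the Fatou--Bieberbach map by a Keller map. The unwanted critical points are moved into the omitted set by the following well known device.

\begin{lemma}\label{lem:points}
Let $B\subset\C^n$, $n\ge2$, be a closed ball, $P\subset\mathring B$ a finite set, and $r\in\N$. Let $\Sigma$ and $\Sigma'$ be disjoint finite subsets of $\C^n\setminus B$ of equal cardinality. There is a polynomial automorphism $\psi$ with $\psi(\Sigma')=\Sigma$ which agrees with the identity to order $r$ on $P$ and is as close to the identity as desired on a given compact subset of $\mathring B$.
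\end{lemma}

\begin{proof}
We move the points one at a time, keeping fixed the finite set $R$ of the current positions of the others. Suppose that the complex line through two points $p\ne p'$ misses $B\cup R$. It lies in a complex hyperplane missing $B\cup R$, so there is a linear form $\lambda$ with $\lambda(p)=\lambda(p')\notin\lambda(B\cup R)$. By Runge's theorem there is a polynomial $u$ with $u(\lambda(p))=1$ which vanishes to order $r$ on $\lambda(P\cup R)$ and is arbitrarily small on the disc $\lambda(B)$. The shear $z\mapsto z+u(\lambda(z))(p'-p)$ takes $p$ to $p'$, agrees with the identity to order $r$ on $P\cup R$, and is close to the identity on $B$.

Such a line passes through every point $p\notin B\cup R$, and the condition on the pair $(p,p')$ is open. Since $\C^n\setminus(B\cup R)$ is connected, any two of its points are joined by a finite chain of these moves. Fix all the chains first, and then choose the polynomials $u$ small enough.
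\end{proof}

\begin{proof}[Proof of Theorem \ref{th:poly}]
By \cite[Theorem 2.1]{F:Acta}, the function $f$ can be approximated on $K$, and interpolated to any order on $P$, by entire functions with critical locus $P$. So we may assume that $f$ is entire. By Lemma \ref{lem:shear} we may also assume that $P$ lies on the axis $\Lambda=\C\times\{0\}^{n-1}$. Choose a closed ball $B$ with $K\subset\mathring B$.

In the notation (\ref{eq:E}), let $E_1$ be the product of the map $(c/2,b,a)$ and the identity of $\C^{n-3}$. It fixes the origin, and its differential there is the identity. Hence the Keller maps $E_\delta(z)=\delta^{-1}E_1(\delta z)$ converge to the identity on compacts as $\delta\to0$. By Lemma \ref{lem:E}, each $E_\delta$ omits an infinite set, fixes $\Lambda$ pointwise, and satisfies $E_\delta^{-1}(\Lambda)=\Lambda$. In particular,
\begin{equation}\label{eq:P}
	E_\delta^{-1}(P)=P.
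\end{equation}
Fix $\delta>0$ so small that $E_\delta(K)\subset\mathring B$ and $E_\delta$ maps an open neighborhood $D$ of $B$ biholomorphically onto a neighborhood of $B$. The function $f_1=f\circ(E_\delta|_D)^{-1}$ is holomorphic near $B$ and has critical locus $P$.

Approximate $f_1$ near $B$ by a polynomial $h$ which agrees with it to order $r$ on $P$. Let $\chi_1,\ldots,\chi_l$ generate the ideal of polynomials vanishing to order $r$ on $P$. After adding $\sum_j\chi_j\lambda_j$ to $h$, with small generic affine functions $\lambda_j$, Sard's theorem shows that the critical points of $h$ outside $P$ are nondegenerate. The algebraic set $\Crit(h)$ is then finite.

We may assume that $r$ was taken so large that $h$ and $f_1$ have the same Jacobian ideal at every point of $P$; this is possible by Nakayama's lemma. If the approximation is close enough, $dh$ has no zeros on the boundary of $B$, and it has as many zeros in $B$ as $df_1$, counted with multiplicities. Therefore
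\[
	\Crit(h)=P\cup\Sigma,\qquad\Sigma\subset\C^n\setminus B\ \text{ finite}.
\]

Choose a set $\Sigma'$ of the same cardinality as $\Sigma$ which is disjoint from $\Sigma$ and is omitted by $E_\delta$. It lies outside $B$, since $B\subset E_\delta(D)$. Let $\psi$ be given by Lemma \ref{lem:points}, close to the identity on $E_\delta(K)$, and put
\[
	q=h\circ\psi\circ E_\delta.
\]
This polynomial approximates $f$ on $K$ and agrees with it to order $r$ on $P$. Since $\psi\circ E_\delta$ is \'etale, (\ref{eq:P}) gives
\[
	\Crit(q)=E_\delta^{-1}\bigl(\psi^{-1}(P\cup\Sigma)\bigr)=E_\delta^{-1}(P\cup\Sigma')=P. \qedhere
\]
\end{proof}

\end{document}
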